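# Zero distribution of multiple orthogonal polynomials for arbitrary complex polynomial potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiple orthogonal polynomials of types I and II for weights $e^{-NV_1},\dots,e^{-NV_r}$ on unbounded contours have a limiting zero distribution along every ray of multi-indices. The $V_j$ are arbitrary complex polynomials of degree at least two, and no symmetry, genericity or normality is assumed. We characterize the limit by a uniqueness theorem for families of subharmonic functions. It is governed by an irreducible algebraic curve with purely imaginary periods. In particular, this covers the weight $e^{-x^3+\tau x}$ for all ratios of the two indices and all complex limits of $\tau/N^{2/3}$.

## 1. Introduction

### 1.1 Previous results

Van Assche, Filipuk and Zhang [VFZ] studied the type II multiple orthogonal polynomials $P_{k,l}$ for $e^{-x^3}$ on two contours. They found the limiting zero distribution for $k=l$ and posed the non-diagonal case as an open problem. They also noted that the symmetry they use is lost for $e^{-x^3+\tau x}$. The case $k=0$ is in [DHK].

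The best result I know for this problem is due to Martínez-Finkelshtein and Silva [MS1, MS2]. For the weight $e^{-x^3}$ they obtain zero distributions and strong asymptotics, for both types, when $k/(k+l)\to a\in(0,\frac12)$ and $a\ne a_c\approx0.2578$. The range $a>\frac12$ follows by symmetry. Their proof rests on a detailed study of an explicit one-parameter family of curves.

For general potentials, the following is known.

* For **one** weight, the theorem of Gonchar and Rakhmanov [GR] and the existence of S-curves (Kuijlaars and Silva [KS]; see also Bertola [B]) give the zero distribution. In [MS2] an extension of this theory to arbitrarily many weights without symmetry is described as "nowhere in sight".
* For two real weights $e^{-N(V(x)\pm ax)}$ on $\mathbb R$, [MS3] obtains a spectral curve along subsequences, assuming that the zeros stay bounded.
* Related results for several weights assume rotational symmetry [LV] or well-separated singularities [R].

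We treat all polynomial potentials and any number of weights.

### 1.2 Setting

Let $V_1,\dots,V_r$ be complex polynomials of degree at least $2$ with $V_j(0)=0$. They need not be distinct. Let $\Gamma_{j,m}$, $1\le m\le\deg V_j$, be the rays from $0$ on which the leading term of $V_j$ is positive, oriented outward. Fix cycles
$$\gamma_j=\sum_m c_{j,m}\Gamma_{j,m},\qquad c_{j,m}\in\mathbb C,\qquad \sum_m c_{j,m}=0 .$$
By Cauchy's theorem, these include all contours joining two sectors of decay of $e^{-V_j}$. Our only hypothesis is:

**(H)** For each polynomial $V$, the cycles $\gamma_j$ with $V_j=V$ are linearly independent.

Fix $\alpha_1,\dots,\alpha_r>0$ and put $|\alpha|=\sum_{j\ge1}\alpha_j$, $\alpha_0=-|\alpha|$ and $V_0=0$. Let $N$ run through any infinite set of positive integers. Let $V_{j,N}\to V_j$ coefficientwise, with $\deg V_{j,N}=\deg V_j$.

A **type II sequence** consists of polynomials $P_N\not\equiv0$ with $\deg P_N\le|\alpha|N+o(N)$ and
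$$\int_{\gamma_j}z^kP_Ne^{-NV_{j,N}}\,dz=0\quad(0\le k<n_j,\ 1\le j\le r),\qquad n_j=\alpha_jN+o(N).$$

A **type I sequence** consists of nonzero polynomial vectors $(A_{1,N},\dots,A_{r,N})$ with $\deg A_{j,N}\le\alpha_jN+o(N)$ and
$$\sum_j\int_{\gamma_j}z^kA_{j,N}e^{-NV_{j,N}}\,dz=0\quad(0\le k<n_0),\qquad n_0=|\alpha|N+o(N).$$

Such sequences exist by linear algebra, and they include the usual multiple orthogonal polynomials. For a polynomial $p\not\equiv0$ put $\chi_N(p)=\frac1N\sum_{p(\zeta)=0}\delta_\zeta$, counting multiplicities. Weak convergence refers to bounded continuous test functions.

### 1.3 New results

**Theorem 1.** Assume (H). There are positive measures $\mu,\mu_1,\dots,\mu_r$ of masses $|\alpha|,\alpha_1,\dots,\alpha_r$, depending only on the data $(V_j,\gamma_j,\alpha_j)_j$, with the following properties.

**(a)** For every type II sequence, $\chi_N(P_N)\to\mu$ weakly.

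**(b)** For every type I sequence and every $j$, we have $A_{j,N}\not\equiv0$ for large $N$, and $\chi_N(A_{j,N})\to\mu_j$ weakly.

**(c)** There is an irreducible polynomial $Q(z,y)$, monic of degree $r+1$ in $y$, whose roots satisfy
$$y_i(z)=V_i'(z)-\frac{\alpha_i}{z}+o(1/z),\qquad z\to\infty,\quad 0\le i\le r.$$
On its Riemann surface, $\operatorname{Re}(y\,dz)=dh$ for a single-valued harmonic function $h$. For almost every $z$, the numbers
$$\int\frac{d\mu(s)}{z-s}\qquad\text{and}\qquad V_j'(z)-\int\frac{d\mu_j(s)}{z-s}$$
are roots of $Q(z,\cdot)$.

**(d)** The measures have no atoms and are carried by the analytic arcs on which two branches of $h$ agree. The measure $\mu$ has compact support.

Hypothesis (H) is necessary. If it fails, take $V_{j,N}=V_j$. The $n_j$ conditions for some $j$ then follow from the others, so $n_j$ zeros of $P_N$ can be prescribed at will.

The next theorem identifies the limits without reference to polynomials. Let $\Sigma$ be the union of all the closed rays. Choose a function $b_j$ that is constant between consecutive rays of $V_j$ and increases by $c_{j,m}$ on crossing $\Gamma_{j,m}$ counterclockwise. Let $e_0,\dots,e_r$ be the standard basis of $\mathbb C^{r+1}$. For $z\notin\Sigma$ define two bases, dual under the bilinear dot product:
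$$\sigma_0=e_0,\quad \sigma_j=e_j+b_j(z)e_0;\qquad\quad \sigma_0^*=e_0-\sum_jb_j(z)e_j,\quad \sigma_j^*=e_j .$$
Put
$$\varphi_i(z)=\operatorname{Re}V_i(z)-\alpha_i\log^+|z|,\qquad 0\le i\le r.$$

We count the constant $-\infty$ as subharmonic. A **subharmonic family** assigns to each $v\in\mathbb C^{r+1}$ a subharmonic function $U_v$ on $\mathbb C$, not all identically $-\infty$, such that
$$U_0\equiv-\infty,\qquad U_{av+bw}\le\max(U_v,U_w)\quad(a,b\in\mathbb C).$$

**Theorem 2.** Assume (H). Up to one additive constant, there is exactly one subharmonic family $U$ such that, for some $C$,
$$U_{\sigma_i(z)}(z)\le\varphi_i(z)+C\qquad(z\notin\Sigma,\ 0\le i\le r).\tag{1}$$
In the same sense there is exactly one subharmonic family $U^*$ such that
$$U^*_{\sigma_i^*(z)}(z)\le-\varphi_i(z)+C\qquad(z\notin\Sigma,\ 0\le i\le r).\tag{2}$$
The measures of Theorem 1 are $\mu=\frac1{2\pi}\Delta U_{e_0}$ and $\mu_j=\frac1{2\pi}\Delta U^*_{e_j}$.

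**Corollary 3 (the cubic weight).** Let $P_{k,l}\not\equiv0$ have degree at most $N=k+l$. Suppose it satisfies $k$ and $l$ orthogonality conditions on the two contours of [VFZ], for the weight $e^{-x^3+\tau x}$. Let
$$N\to\infty,\qquad k/N\to a\in[0,1],\qquad \tau/N^{2/3}\to t\in\mathbb C.$$
Then $\chi_N\big(P_{k,l}(N^{1/3}\,\cdot)\big)$ converges weakly to a compactly supported probability measure $\mu_{a,t}$, which is weakly continuous in $(a,t)\in[0,1]\times\mathbb C$. For $0<a<1$, the function $\eta=3z^2-t-\int(z-s)^{-1}d\mu_{a,t}(s)$ satisfies
$$\eta^3-(3z^2-t)\eta^2+(3z+c)\eta-3a(1-a)=0,\qquad c=3\int s\,d\mu_{a,t}(s).\tag{3}$$

For $t=0$, the substitution $\xi=\eta-z^2$ puts (3) in the form of the curve in [MS2]. If also $a=\frac12$, then $c=0$ by symmetry. The substitution $z=2^{-1/3}x$, $\eta=3\cdot2^{-2/3}\Phi$ then gives the equation $\Phi=(x-\frac1{3\Phi})^2$ of [VFZ].

Our results concern zero distributions. We do not claim normality, ratio asymptotics or strong asymptotics in this generality.

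### 1.4 Method and credits

We first study one type II sequence along an ultrafilter. It yields a family of non-Archimedean norms indexed by $z$ (Sections 3–5). A Liouville-type theorem then shows that every subharmonic family obeying the upper bounds agrees with this one up to a constant (Section 6). For all other sequences, only the easy upper bounds of Section 2 are needed.

The norms are a concrete form of the harmonic maps to buildings that Katzarkov, Noll, Pandit and Simpson [KNPS] attach to WKB problems. The uniqueness argument is modelled on the subharmonicity of the distance between harmonic maps [GS]. Subharmonic limits of linear combinations of entire functions appear in work of Eremenko and Sodin [ES]. Wronskian differential equations for Hermite–Padé polynomials are classical [N, MRS], and the polynomials $p_V$ below are the "electrostatic partners" of [MOS]. Theorem 1(c) has the form predicted by Nuttall's programme [N]. We use no theorem from these works.

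Throughout, $\|f\|=\max_{|z|\le1}|f(z)|$ and $D_R=\{|z|<R\}$. Constants $C$ may change from line to line and do not depend on $N$.

## 2. Upper bounds

For $f$ equal to a polynomial times $e^{-NV_{j,N}}$, put
$$\mathcal C_jf(z)=\frac1{2\pi \mathrm i}\int_{\gamma_j}\frac{f(s)}{s-z}\,ds .$$

**Lemma 4.** Fix $C_0$. Let $N$ be large and $f=pe^{-NV_{j,N}}$, where $\deg p\le C_0N$ and $\|p\|\le1$. Then $\mathcal C_jf-b_jf$ extends to an entire function, and $|\mathcal C_jf|\le e^{CN}$ off $\Sigma$. The same bound holds for the analytic continuation of $\mathcal C_jf$ from any $z\notin\Sigma$ to the unit disc about $z$.

*Proof.* We have $|p(s)|\le\max(1,|s|)^{C_0N}$. Hence $|f(s)|\le e^{CN-|s|}$ within distance $2$ of the rays of $V_j$. This gives the bound when $z$ is at distance more than $1$ from these rays.

Otherwise, replace the part of $\gamma_j$ in the unit disc about $z$ by a combination of boundary arcs with bounded coefficients. This is possible because $\sum_mc_{j,m}=0$. It changes the integral by a bounded multiple of $f(z)$, and the bound follows.

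By the Plemelj formula, $\mathcal C_jf-b_jf$ has no jumps. It is bounded near $0$, so it is entire. The continuation from $z$ to $\zeta$ is therefore $\mathcal C_jf(\zeta)+(b_j(z)-b_j(\zeta))f(\zeta)$. The last term vanishes unless $\zeta$ is within distance $1$ of a ray of $V_j$. ∎

**Type II.** Normalize $\|P_N\|=1$ and drop the index $N$. Put
$$R_0=F_0=P,\qquad R_j=e^{NV_{j,N}}\,\mathcal C_j(Pe^{-NV_{j,N}}),\qquad F_j=R_j-b_jP,\qquad F_v=\sum_i v_iF_i .$$
The $F_i$ are entire, and $F_{\sigma_i(z)}=R_i$ near $z$. For $f=Pe^{-NV_{j,N}}$, orthogonality gives $z^{n_j}\mathcal C_jf=\mathcal C_j(s^{n_j}f)$. By Lemma 4,
$$|R_j|\le e^{CN}|e^{NV_{j,N}}|\max(1,|z|)^{-n_j}.$$
Thus
$$\tfrac1N\log|R_i(z)|\le\varphi_i(z)+C+o(1)\qquad(z\notin\Sigma,\ 0\le i\le r),\tag{4}$$
where $C$ is independent of $z$ and $o(1)$ is uniform on bounded sets. For fixed $N$, the last assertion of Lemma 4 and Cauchy's estimates also give
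$$e^{-NV_{j,N}}R_j^{(a)}=O\big(|z|^{-n_j+a\deg V_j}\big),\qquad z\to\infty,\ z\notin\Sigma.\tag{5}$$

**Type I.** Normalize $\max_j\|A_j\|=1$ and put
$$G_j=A_je^{-NV_{j,N}},\qquad G_0=\sum_{j\ge1}(b_jG_j-\mathcal C_jG_j),\qquad G_v=\sum_iv_iG_i.$$
These functions are entire. We have $G_{\sigma_0^*}=-\sum_j\mathcal C_jG_j=-z^{-n_0}\sum_j\mathcal C_j(s^{n_0}G_j)$. As before,
$$\tfrac1N\log|G_{\sigma_i^*(z)}(z)|\le-\varphi_i(z)+C+o(1)\qquad(z\notin\Sigma,\ 0\le i\le r).\tag{6}$$

## 3. Limits along an ultrafilter

Fix a free ultrafilter $\omega$ on the set of indices $N$. In Sections 3–5, limits in $N$ are taken along $\omega$, and estimates hold for all $N$ in some set belonging to $\omega$.

A sequence $f=(f_N)$ of entire functions is **moderate** if $\sup_N\frac1N\log\sup_{D_R}|f_N|<\infty$ for every $R$. It is **negligible** if, in addition, $\frac1N\log\sup_{D_R}|f_N|\to-\infty$ for every $R$. By the three circles theorem, it suffices to check the latter for $R=1$.

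We use the following compactness theorem [Hö, Theorem 4.1.9]. A sequence of subharmonic functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

So for moderate, non-negligible $f$, the limit
$$\ell(f)=\lim_\omega\tfrac1N\log|f_N|$$
exists in $L^1_{\rm loc}$ and is subharmonic. For negligible $f$ put $\ell(f)\equiv-\infty$. An inequality between subharmonic functions that holds almost everywhere holds everywhere. Therefore, at every point,
$$\ell(fg)=\ell(f)+\ell(g),\qquad \ell(f+g)\le\max(\ell(f),\ell(g)).$$
As with any ultrametric inequality, equality holds in the second relation wherever $\ell(f)\ne\ell(g)$.

It follows that the ring $\mathcal O$ of moderate sequences modulo negligible ones is an integral domain. By Cauchy's estimates, $d/dz$ acts on it.

The classes of sequences of constants form a field $K\supset\mathbb C$, Robinson's asymptotic field. On $K$ we write $\nu(c)=\lim_\omega\frac1N\log|c_N|$. Note that $\nu=0$ on $\mathbb C\setminus\{0\}$. For a vector or matrix over $K$, $\nu$ denotes the maximum over the entries. Evaluation at a point maps $\mathcal O$ to $K$.

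**Lemma 5.** (a) If $g\ne0$ in $\mathcal O$ and $k\ge1$, then
$$\int_{D_2}\Big(\big|\log|g_N|\big|+|g_N^{(k)}/g_N|^{1/k}\Big)\,dA\le CN.$$
(b) Elements of $\mathcal O$ that are linearly independent over $K$ have nonzero Wronskian in $\mathcal O$.

*Proof.* (a) Convergence in $L^1_{\rm loc}$ gives $\int_{D_5}|\log|g_N||\,dA=O(N)$. Testing the Laplacian against a cutoff function shows that $g_N$ has $O(N)$ zeros $\zeta$ in $D_4$. Write $g_N=e^\psi\prod(z-\zeta)$ on $D_4$. The harmonic function $\operatorname{Re}\psi$ has $L^1$ norm $O(N)$, so each derivative of $\psi$ is $O(N)$ on $D_2$. Hence
$$|g_N^{(k)}/g_N|^{1/k}\le C\Big(N+\sum_\zeta|z-\zeta|^{-1}\Big)$$
on $D_2$, and we integrate.

(b) In a differential field, elements are linearly dependent over the constants if and only if their Wronskian vanishes [PS, Lemma 1.12]. So it suffices to show that the constants of the fraction field of $\mathcal O$ lie in $K$.

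Let $f'g=fg'$ with $g\ne0$. By (a) and Fubini's theorem, there is $\rho_N\in[1,2]$ such that $|\log|g_N||$ and $|g_N'/g_N|$ have integrals $O(N)$ over the circle $|z|=\rho_N$. Thus $|g_N|\ge e^{-CN}$ on this circle, and $c_N=(f_N/g_N)(\rho_N)$ defines an element $c\in K$.

On the circle, $(f_N/g_N)'$ is $O(e^{-C'N})$ for every $C'$. The same then holds for $f_N-c_Ng_N$. By the maximum principle, $f-cg$ is negligible. ∎

## 4. A differential equation

In Sections 4 and 5 we fix one type II sequence with
$$V_{j,N}=V_j,\qquad n_j=\lfloor\alpha_jN\rfloor,\qquad \deg P\le n_1+\dots+n_r,\qquad\|P\|=1 .$$
By (4), the $F_i$ define elements of $\mathcal O$, and $P\ne0$ there. We write $W$ for Wronskians.

**Lemma 6.** $F_0,\dots,F_r$ are linearly independent over $K$.

*Proof.* We use two elementary facts as $R\to\infty$.

(i) Let $p\ne0$ in $\mathcal O$ be represented by polynomials of degree $O(N)$. Then $\ell(p)\le C(1+\log^+|z|)$, and the mean of $\ell(p)$ over $D_R$ is nondecreasing in $R$. So the mean of $|\ell(p)|$ is $O(\log R)$. Hence $|\ell(p)|\le R^{1/4}$ on $D_R$ outside a set of area $o(R^2)$.

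(ii) If $T$ is a nonconstant polynomial, then $|\operatorname{Re}T|\ge R^{1/2}$ on $D_R$ outside a set of area $o(R^2)$.

Suppose $\sum v_iF_i=0$ with $v_i\in K$. For each distinct $V$ among $V_1,\dots,V_r$ put
$$F^V=\sum_{j:V_j=V}v_jF_j,\qquad p_V=e^{-NV}W(P,F^V).$$
Since $W(P,F_j)=W(P,R_j)$, estimate (5) and Liouville's theorem show that $p_V$ is represented by polynomials of degree $O(N)$. Also $\sum_Vp_Ve^{NV}=0$.

By (i) and (ii), there is a point at which the functions $\ell(p_V)+\operatorname{Re}V$, for those $V$ with $p_V\ne0$, are finite and pairwise distinct. If there were such a $V$, then $\ell$ of the sum would be finite at that point. So every $p_V=0$, and Lemma 5(b) gives $F^V=c_VP$ with $c_V\in K$.

Fix $V$ and a sector between two consecutive rays of $V$. In this sector,
$$\sum_{j:V_j=V}v_jR_j=\kappa P,\qquad \kappa=c_V+\sum_{j:V_j=V}v_jb_j\in K.$$
By (4), $\nu(\kappa)+\ell(P)\le\operatorname{Re}V+C$ there. But $\operatorname{Re}V\le-R^{1/2}$ on a part of the sector that fills a fixed positive proportion of $D_R$. By (i), $\kappa=0$.

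Comparing adjacent sectors gives $\sum_{j:V_j=V}v_jc_{j,m}=0$ for all $m$. By (H), $v_j=0$ for all $j\ge1$. Then $v_0P=0$, so $v_0=0$. ∎

Define entire functions $q_k=q_{k,N}$ by
$$e^{-N\sum_jV_j}\,W(F_0,\dots,F_r,F)=q_0F^{(r+1)}+q_1F^{(r)}+\dots+q_{r+1}F .$$
Off $\Sigma$ we may replace each $F_i$ by $R_i$ in the determinant. By (5) and $\deg P\le\sum n_j$, each $q_k$ is a polynomial of degree at most $d=(r+1)\sum_j\deg V_j$. This bound does not depend on $N$.

Moreover, $q_0=e^{-N\sum V_j}W(F_0,\dots,F_r)$. By Lemmas 5 and 6,
$$\lim_\omega\tfrac1N\log\|q_0\|\ \text{ is finite}.\tag{7}$$

**Lemma 7.** $\|q_k\|\le CN^k\|q_0\|$ for $1\le k\le r+1$.

*Proof.* Put $w_0=1$ and $w_i=W(F_0,\dots,F_{i-1})$. These are nonzero in $\mathcal O$. The monic operator annihilating $F_0,\dots,F_r$ has the Frobenius factorization
$$\Big(\frac d{dz}-\theta_{r+1}\Big)\cdots\Big(\frac d{dz}-\theta_1\Big),\qquad\theta_i=\frac{w_i'}{w_i}-\frac{w_{i-1}'}{w_{i-1}}.$$
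So $q_k/q_0$ is a fixed polynomial in the quantities $w_i^{(a)}/w_i$. It is homogeneous of weight $k$ when $w_i^{(a)}/w_i$ is given weight $a$.

By Lemma 5(a) and Chebyshev's inequality, $|q_k|\le CN^k|q_0|\le C2^dN^k\|q_0\|$ on a subset of $D_2$ of area at least $1$. Such a set contains $d+1$ points whose mutual distances are bounded below in terms of $d$ alone. Lagrange interpolation finishes the proof. ∎

Consequently, the polynomials $N^{-k}q_k/\|q_0\|$ converge to polynomials $\hat q_k$, with $\hat q_0\not\equiv0$. Put
$$Q(z,y)=y^{r+1}+\sum_{k=1}^{r+1}\frac{\hat q_k(z)}{\hat q_0(z)}\,y^{r+1-k}.$$
Choose a finite set $S$ containing the zeros of $\hat q_0$, large enough that the following holds. Off $S$, the roots $y_0,\dots,y_r$ of $Q$ are locally holomorphic, and any two are either identical or nowhere equal.

The matrix $\Psi_N=\big(N^{-a}F_i^{(a)}\big)_{a,i=0}^r$ satisfies
$$\Psi_N'=NL_N\Psi_N,\tag{8}$$
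where $L_N$ converges to the companion matrix $L$ of $Q$, locally uniformly off $S$. Let $\Psi(z)$ be the class of $\Psi_N(z)$ over $K$. For $z\notin S$, (7) gives
$$\nu(\det\Psi(z))=\sum_j\operatorname{Re}V_j(z)+\text{const}=\sum_i\varphi_i(z)+\text{const}.$$
In particular $\Psi(z)$ is invertible. Define
$$u_z(v)=\nu(\Psi(z)v),\qquad v\in K^{r+1},\ z\notin S .$$

For $z\notin S\cup\Sigma$, let $\widehat\Psi(z)$ be the matrix with columns $e^{-N\varphi_i(z)}\Psi(z)\sigma_i(z)$. By (4) and Cauchy's estimates on small discs, $\nu(\widehat\Psi(z))\le C$. Since $\nu(\det\widehat\Psi(z))$ is constant, Cramer's rule gives
$$\nu\big(\widehat\Psi(z)^{\pm1}\big)\le C\tag{9}$$
with $C$ independent of $z$. Hence, for all $c_i\in K$ not all zero,
$$\Big|\,u_z\Big(\sum_ic_i\sigma_i(z)\Big)-\max_i\big(\nu(c_i)+\varphi_i(z)\big)\Big|\le C\qquad(z\notin S\cup\Sigma).\tag{10}$$

## 5. Local asymptotics and the spectral curve

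The next lemma is a version of the classical block diagonalization of singularly perturbed systems [W]. We prove it because $L_N$ is only known to converge.

**Lemma 8.** Each $z_0\notin S$ has a neighbourhood on which
$$\Psi(z)=M(z)\,e^{N\Phi(z)}\,\Theta,\qquad\Phi(z)=\operatorname{diag}\Big(\int_{z_0}^zy_i\Big),$$
where $\Theta\in GL_{r+1}(K)$ does not depend on $z$ and $\nu(M(z)^{\pm1})\le0$.

*Proof.* List identical roots consecutively; this defines a block structure. The confluent Vandermonde matrix $T(z)$ of the roots is holomorphic and invertible near $z_0$. It satisfies $T^{-1}LT=Y+J$, where $Y=\operatorname{diag}(y_i)$ and $J$ is constant and supported on the superdiagonal.

On a small disc about $z_0$ put
$$\epsilon_N=\big(\sup|L_N-L|+1/N\big)^{1/(r+1)},\qquad T_N=T\operatorname{diag}(1,\epsilon_N,\dots,\epsilon_N^r).$$
Then $T_N^{\pm1}=O(N)$. The substitution $\Psi_N=T_N\widetilde\Psi$ turns (8) into
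$$\widetilde\Psi'=N(Y+E)\widetilde\Psi,\qquad E=O(\epsilon_N)\to0 .$$

Take a small closed square $\Omega$ centred at $z_0$. Choose its side directions $e$ so that $\operatorname{Re}\big((y_i-y_j)(z_0)e\big)\ne0$ whenever $y_i\not\equiv y_j$. If $\Omega$ is small enough, there are $\delta>0$ and, for each such ordered pair, a vertex $p_{ij}$ with
$$\operatorname{Re}\big((y_i-y_j)(\zeta)(z-p_{ij})\big)\le-\delta|z-p_{ij}|\qquad(z,\zeta\in\Omega).$$
With integration along segments, the operator
$$I_{ij}f(z)=N\int_{p_{ij}}^z\exp\Big(N\int_s^z(y_i-y_j)\Big)f(s)\,ds$$
therefore has norm at most $1/\delta$ in the supremum norm. It acts on functions continuous on $\Omega$ and holomorphic inside.

For a matrix $X$ of such functions with zero diagonal blocks, let $B(X)$ be the block diagonal part of $E(I+X)$. Then
$$\mathcal F(X)=E(I+X)-(I+X)B(X)$$
has zero diagonal blocks. On the ball $\sup|X|\le\frac12$, its norm and Lipschitz constant are $O(\epsilon_N)$. By the contraction principle, the equations $X_{ij}=I_{ij}\mathcal F(X)_{ij}$ have a solution in this ball. It satisfies $X'=N(YX-XY+\mathcal F(X))$.

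Let $Z'=NB(X)Z$ with $Z(z_0)=I$. Then $Z$ is block diagonal, so it commutes with $Y$. Gronwall's inequality gives $|Z^{\pm1}|\le e^{CN\epsilon_N}$. Differentiation shows that $(I+X)Ze^{N\Phi}$ is a fundamental solution of the equation for $\widetilde\Psi$. Take $M=T_N(I+X)Z$ and $\Theta=M(z_0)^{-1}\Psi(z_0)$. ∎

Let $v_i$ be the columns of $\Theta^{-1}$ and $h_i=\operatorname{Re}\int_{z_0}^z y_i$. Near $z_0$ we obtain
$$u_z\Big(\sum_ic_iv_i\Big)=\max_i\big(\nu(c_i)+h_i(z)\big)\quad(c_i\in K),\qquad 2\,\partial_z h_i=y_i .\tag{11}$$
A **chart** is a connected open subset of $\mathbb C\setminus S$ together with a basis $(v_i)$ of $K^{r+1}$ and harmonic functions $h_i$ satisfying (11). In particular, $u_z(v)$ is subharmonic in $z$ off $S$.

**Lemma 9.** $Q$ is an irreducible polynomial in $(z,y)$. Its roots can be labelled so that, for some real $\kappa_i$,
$$y_i=V_i'-\frac{\alpha_i+\mathrm i\kappa_i}{z}+o(1/z),\qquad z\to\infty .\tag{12}$$

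*Proof.* **Step 1: there are no poles.** Take $R$ with $S\subset D_{R-1}$, and let $\epsilon\in\mathbb C$ with $|\epsilon|\le1$. The matrix function
$$\frac{q_0(z)}{\|q_0\|}\,\Psi_N(z+\epsilon)\Psi_N(z)^{-1}$$
is entire. By (8) and Gronwall's inequality, it is bounded by $Ce^{CN|\epsilon|}$ on $|z|=R$, and hence on $D_R$. Thus
$$\nu\big(\Psi(z+\epsilon)\Psi(z)^{-1}\big)\le C|\epsilon|\qquad(z\in D_R\setminus S).$$
For small $\epsilon$, Lemma 8 shows that the left side equals $\max_i\operatorname{Re}\int_z^{z+\epsilon}y_i$. So $|y_i|\le C$ on $D_R\setminus S$, and the coefficients of $Q$ are polynomials.

**Step 2: behaviour at infinity.** Work far out in a sector disjoint from $\Sigma$, where the $y_i$ are convergent Puiseux series. Fix a ray $z_t=te^{\mathrm i\theta}$ in it, and put $\rho_i(t)=\operatorname{Re}(e^{\mathrm i\theta}y_i(z_t))$. For large $t_0$ we can relabel so that $\rho_0\ge\dots\ge\rho_r$ on $[t_0,\infty)$, with any two either identical or nowhere equal.

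Let $\lambda_k(t)$ be the maximum of $\nu$ over the $k\times k$ minors of $\Psi(z_t)\Psi(z_{t_0})^{-1}$. We claim that
$$\lambda_k(t)=\int_{t_0}^t(\rho_0+\dots+\rho_{k-1})\qquad(t\ge t_0).\tag{13}$$
By Lemma 8 and the Cauchy–Binet formula, (13) holds for $t$ near $t_0$. For the same reason, $\lambda_k$ has locally the form $\max_{|I|=k}\big(\text{const}_I+\int\sum_{i\in I}\rho_i\big)$.

So the difference of the two sides of (13) is locally a maximum of finitely many functions, each constant or strictly decreasing. Suppose the difference vanishes on an interval ending at $t_1$. Then one of these functions near $t_1$ is the constant $0$, and the others are at most $0$ from $t_1$ on. So the difference vanishes beyond $t_1$ as well. This proves (13).

The basis $(\sigma_i)$ is constant in the sector. By (9), $\lambda_k(t)$ therefore equals the sum of the $k$ largest numbers $\varphi_i(z_t)$, up to $O(1)$. The order of these numbers is fixed for large $t$. Subtracting (13) for consecutive $k$, we find a labelling of the roots for which
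$$\operatorname{Re}\int_{z_{t_0}}^{z_t}y_i=\varphi_i(z_t)+O(1)\qquad(0\le i\le r).$$

One labelling must work for infinitely many $\theta$. For this labelling write
$$\int^z y_i-V_i(z)+\alpha_i\log z=\sum_{\beta>0}a_\beta z^\beta+a_0\log z+O(1),$$
where the sum is finite. The real part is bounded on infinitely many rays. This forces $a_\beta=0$ for all $\beta>0$ and $\operatorname{Re}a_0=0$, which is (12).

**Step 3: irreducibility.** Let $(y_i)_{i\in I}$ be the roots of a factor of $Q$ that is monic in $y$. Their sum is a polynomial in $z$, so (12) gives $\sum_{i\in I}\alpha_i=0$. Since $\alpha_0=-\sum_{j\ge1}\alpha_j$ and $\alpha_1,\dots,\alpha_r>0$, the set $I$ is empty or all of $\{0,\dots,r\}$. ∎

Thus the roots of $Q$ are distinct off $S$, and the covering surface
$$\mathcal R=\{(z,y):z\notin S,\ Q(z,y)=0\}$$
is connected.

We also need the dual of $u$:
$$u_z^*(\xi)=\max_{v\ne0}\big(\nu(\xi\cdot v)-u_z(v)\big),\qquad\xi\in K^{r+1}.$$
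In a chart, $u_z^*(\xi)=\max_i(\nu(\xi\cdot v_i)-h_i(z))$. So $u^*$ satisfies (11) with the dual basis, the functions $-h_i$, and the irreducible curve $Q(z,-y)=0$. It also satisfies (10) with $\sigma_i^*$ and $-\varphi_i$ in place of $\sigma_i$ and $\varphi_i$.

## 6. Rigidity

A **subharmonic $K$-family** is a function $s_z(v)$ of $z\in\mathbb C$ and $v\in K^{r+1}$, not identically $-\infty$, that is subharmonic in $z$ and satisfies
$$s_z(cv)=\nu(c)+s_z(v)\quad(c\in K),\qquad s_z(v+w)\le\max(s_z(v),s_z(w)).$$

**Lemma 10.** Let $s$ be a subharmonic $K$-family with $s_z\le u_z+C$ for all $z\notin S\cup\Sigma$. Then there is a constant $D$ with $s_z=u_z+D$ for all $z\notin S$. The same holds with $u^*$ in place of $u$.

*Proof.* By subharmonicity, the assumed inequality holds for all $z\notin S$. Put
$$D(z)=\sup_{v\ne0}\big(s_z(v)-u_z(v)\big).$$
In a chart, (11) and the ultrametric inequality give
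$$D(z)=\max_j\big(s_z(v_j)-h_j(z)\big).$$
So $D$ is subharmonic on $\mathbb C\setminus S$, bounded above, and not identically $-\infty$. It extends subharmonically across $S$. By Liouville's theorem it is a finite constant.

Call a point $(z,y_j(z))\in\mathcal R$ *extremal* if $s_z(v_j)=h_j(z)+D$. We check that this does not depend on the chart.

Let $(\tilde v_i,\tilde h_i)$ be another chart near $z$, with the roots labelled in the same way. Write $\tilde v_j=\sum_ia_iv_i$. By (11), $\nu(a_i)+h_i\le\tilde h_j$ near $z$. For $i\ne j$ the harmonic function $h_i-\tilde h_j$ has nonzero gradient, so this inequality is strict. Hence
$$s_z(a_iv_i)<\tilde h_j(z)+D\qquad(i\ne j).$$
If $s_z(\tilde v_j)=\tilde h_j(z)+D$, it follows that $a_j\neq0$ and $s_z(a_jv_j)\ge\tilde h_j(z)+D$. Therefore
$$s_z(v_j)\ge\tilde h_j(z)-\nu(a_j)+D\ge h_j(z)+D.$$
So the point is extremal in the first chart too.

On a chart, the subharmonic function $s_z(v_j)-h_j(z)$ is at most $D$. By the maximum principle, it equals $D$ everywhere or nowhere. The set of extremal points is thus open and closed in $\mathcal R$, and it is nonempty. Since $\mathcal R$ is connected, $s_z(v_j)=h_j(z)+D$ for all $j$, in every chart.

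Finally, let $v=\sum c_jv_j\ne0$. For almost every $z$ in the chart, the numbers $\nu(c_j)+h_j(z)$ with $c_j\ne0$ are distinct. At such points the ultrametric inequality is an equality, so $s_z(v)=u_z(v)+D$. Both sides are subharmonic, so they agree throughout the chart.

We used only (11), the distinctness of the roots and the connectedness of $\mathcal R$. So the proof applies to $u^*$ as well. ∎

The next lemma lets us compare limits that come from unrelated sequences and ultrafilters.

**Lemma 11.** For every subharmonic family $U$ there is a subharmonic $K$-family $s$ with $s_z(w)=U_w(z)$ for $w\in\mathbb C^{r+1}$. Moreover, for each nonzero $v\in K^{r+1}$ there are finitely many $w_a\in\mathbb C^{r+1}$ and $t_a\in\mathbb R$ such that
$$s_z(v)=\max_a\big(t_a+U_{w_a}(z)\big)\qquad\text{for all }z.\tag{14}$$

*Proof.* Define
$$s_z(v)=\inf\Big\{\max_b\big(\nu(\kappa_b)+U_{w_b'}(z)\big):\ v=\sum_b\kappa_bw_b',\ \kappa_b\in K,\ w_b'\in\mathbb C^{r+1}\Big\},$$
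where the sums are finite. The two algebraic axioms are immediate.

Let $\Lambda\subset K$ be a finite-dimensional $\mathbb C$-subspace. Nonzero elements with distinct values of $\nu$ are linearly independent, so $\nu$ takes finitely many values on $\Lambda$. For each finite value $t$, lift a basis of the quotient
$$\{x\in\Lambda:\nu(x)\le t\}\big/\{x\in\Lambda:\nu(x)<t\}.$$
Together these lifts form a basis $(\beta_a)$ of $\Lambda$ with
$$\nu\Big(\sum c_a\beta_a\Big)=\max_{c_a\ne0}\nu(\beta_a)\qquad(c_a\in\mathbb C).$$
This basis extends to one of the same kind for any larger finite-dimensional subspace, because the corresponding quotients inject.

Choose $\Lambda$ to contain the coordinates of $v$, and write $v=\sum\beta_aw_a$ with $w_a\in\mathbb C^{r+1}$. We show that this representation attains the infimum for every $z$.

Given another representation $v=\sum\kappa_bw_b'$, extend the basis so that $\kappa_b=\sum_ac_{ba}\beta_a$ with $c_{ba}\in\mathbb C$. Then $w_a=\sum_bc_{ba}w_b'$, and $c_{ba}\ne0$ implies $\nu(\beta_a)\le\nu(\kappa_b)$. Hence
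$$\nu(\beta_a)+U_{w_a}\le\max_b\big(\nu(\kappa_b)+U_{w_b'}\big).$$
This proves (14) with $t_a=\nu(\beta_a)$, and so $s_z(v)$ is subharmonic in $z$. Taking $\Lambda=\mathbb C$ gives $s_z(w)=U_w(z)$. ∎

## 7. Proofs of the main results

### Existence and uniqueness in Theorem 2

For $v\in\mathbb C^{r+1}$ and $z\notin S$ put $U_v(z)=u_z(v)$. By (11) and (10), this function is subharmonic off $S$ and bounded above near $S$. So it extends subharmonically to $\mathbb C$. The extensions form a subharmonic family satisfying (1).

Let $U'$ be any subharmonic family satisfying (1), and let $s$ be its extension from Lemma 11. For $z\notin S\cup\Sigma$ and $v=\sum c_i\sigma_i(z)$, (1) and (10) give
$$s_z(v)\le\max_i\big(\nu(c_i)+\varphi_i(z)\big)+C\le u_z(v)+C'.$$
By Lemma 10, $U'=U+D$ off $S$, and hence everywhere. The same argument with $u^*$ gives the existence and uniqueness of $U^*$.

Define $\mu$ and $\mu_j$ by the formulas in Theorem 2. It remains to show that they have the properties stated in Theorem 1.

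### Masses and potentials

By (10) and its dual,
$$U_{e_0}=|\alpha|\log^+|z|+O(1),\qquad U^*_{e_j}+\operatorname{Re}V_j=\alpha_j\log^+|z|+O(1).\tag{15}$$
These bounds hold almost everywhere, hence everywhere.

Let $g=a\log^+|z|+O(1)$ be subharmonic on $\mathbb C$, with Riesz measure $\lambda$. Since $g$ is locally bounded, $\lambda$ has no atoms. Jensen's formula shows that $\lambda$ has mass $a$ and that $\int\log^+|s|\,d\lambda<\infty$. The harmonic function $g-\int\log|z-s|\,d\lambda(s)$ is then bounded below, so it is constant.

Thus $\mu$ and $\mu_j$ have the stated masses and no atoms. Up to constants, the functions in (15) are $\int\log|z-s|\,d\mu(s)$ and $\int\log|z-s|\,d\mu_j(s)$.

### Theorem 1(a) and (b)

Take any type II sequence and any free ultrafilter $\omega'$ on its index set. Form the functions $F_v$ of Section 2 for this sequence, and put
$$U'_v=\lim_{\omega'}\tfrac1N\log|F_v|,\qquad v\in\mathbb C^{r+1}.$$
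Since $\|P_N\|=1$, we have $U'_{e_0}\not\equiv-\infty$. By (4), $U'$ is a subharmonic family satisfying (1). So $U'=U+\text{const}$.

Taking Laplacians gives $\chi_N(P_N)\to\mu$ vaguely along $\omega'$. Since $\omega'$ is arbitrary, the whole sequence converges vaguely. The total masses are at most $|\alpha|+o(1)=\mu(\mathbb C)+o(1)$, so the convergence is weak.

For a type I sequence, the limits of $\frac1N\log|G_v|$ along $\omega'$ are not all $-\infty$, by the normalization. By (6) they form a subharmonic family satisfying (2). Hence, for every $j$,
$$\lim_{\omega'}\tfrac1N\log|A_{j,N}|=U^*_{e_j}+\operatorname{Re}V_j+\text{const}\not\equiv-\infty .$$
This holds for every $\omega'$, so $A_{j,N}\equiv0$ for only finitely many $N$. Weak convergence follows as before.

### Theorem 1(c)

Let $s$ be the extension of $U$ itself from Lemma 11. By the uniqueness argument, $s=u+D$. Here $D=0$, because $s$ and $u$ agree on $\mathbb C^{r+1}$.

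In a chart, (14) now gives $h_j=\max_a(t_a+U_{w_a})$. Choose $a$ attaining the maximum at one point. By the maximum principle, it attains the maximum on the whole chart. So there are vectors $w_0,\dots,w_r\in\mathbb C^{r+1}$ with $U_{w_j}=h_j+\text{const}$ on the chart.

These functions have distinct gradients. As at the end of the proof of Lemma 10, it follows that
$$u_z\Big(\sum c_jw_j\Big)=\max_j\big(\nu(c_j)+U_{w_j}(z)\big)\qquad(c_j\in K).$$
In particular, the $w_j$ form a basis. Hence $\mathbb C\setminus S$ is covered by charts whose bases lie in $\mathbb C^{r+1}$. From now on we use only such charts. In each of them,
$$U_{\sum c_iw_i}=\max_{c_i\ne0}h_i,\qquad U^*_\xi=\max_{\xi\cdot w_i\ne0}(-h_i)\qquad(c,\xi\in\mathbb C^{r+1}).\tag{16}$$

Where two such charts overlap, (16) shows that $\tilde h_j$ is a maximum of some of the $h_i$. Since the gradients are distinct, $\tilde h_j=h_j$ when the roots are labelled alike. So the $h_j$ are the branches of one harmonic function $h$ on $\mathcal R$, with $dh=\operatorname{Re}(y\,dz)$. It extends to the points above $S$, where $y\,dz$ is holomorphic.

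The periods of $y\,dz$ around the points at infinity are therefore purely imaginary. This gives $\kappa_i=0$ in (12).

Finally, apply $2\partial_z$ to the potentials (15) and use (16). This gives the statement about Cauchy transforms.

### Theorem 1(d)

By (16), the potentials are harmonic near any point outside $S$ at which the branches of $h$ take distinct values. Since there are no atoms, the measures are carried by the arcs $h_i=h_j$.

It remains to show that $\mu$ has compact support. Near infinity, $y_0$ is the only root tending to $0$, so the branch $h_0$ is single-valued there. Write $z=\rho e^{\mathrm i\theta}$. As $\rho\to\infty$, the Puiseux expansions give
$$h_i=\varphi_i+O(1),\qquad\partial_\theta h_i=-\operatorname{Im}(zV_i'(z))+o(1).$$
If $h_j(z)=U_{e_0}(z)$ with $j\ge1$, then (15) gives $\operatorname{Re}V_j(z)=O(\log\rho)$. In that case $|\operatorname{Im}(zV_j'(z))|\sim\deg V_j\cdot|V_j(z)|$. So $\partial_\theta(h_j-h_0)\ne0$ at $z$ once $\rho$ is large.

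Fix a large $\rho$ and put $f(\theta)=(U_{e_0}-h_0)(\rho e^{\mathrm i\theta})$. By (16), $f$ is locally a maximum of finitely many real-analytic functions. So it is continuous and piecewise analytic, and $f'$ can only jump upward. On each piece, either $f\equiv0$ (the branch $h_0$) or $f'$ has no zeros (a branch $h_j$ with $j\ge1$).

The sign of $f'$ is therefore nondecreasing. Since $f$ is periodic, this sign is constant and equal to $0$. So $f\equiv0$. Thus $U_{e_0}=h_0$ is harmonic near infinity.

This completes the proofs of Theorems 1 and 2. ∎

### Proof of Corollary 3

The substitution $x=N^{1/3}z$ gives $V_{j,N}=z^3-\tau N^{-2/3}z\to z^3-tz$. With outward orientations, the contours are $\Gamma_0-\Gamma_1$ and $\Gamma_0-\Gamma_2$, where $\Gamma_m=e^{2\pi\mathrm im/3}[0,\infty)$. They are linearly independent.

For $0<a<1$, apply Theorem 1 with $(\alpha_1,\alpha_2)=(a,1-a)$. For $a\in\{0,1\}$, discard the $o(N)$ conditions on one contour and apply it with $r=1$ and $\alpha_1=1$.

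For continuity, let $(a_m,t_m)\to(a,t)$, and fix a metric for weak convergence. Choose increasing $N_m$ so that the scaled zero counting measure for $N=N_m$, $k=\lfloor a_mN_m\rfloor$, $\tau=t_mN_m^{2/3}$ is within $1/m$ of $\mu_{a_m,t_m}$. By the first part, these counting measures tend to $\mu_{a,t}$. Hence $\mu_{a_m,t_m}\to\mu_{a,t}$.

For (3), put $\eta_i=3z^2-t-y_i$. Near infinity,
$$y_0=\frac1z+\frac{c}{3z^2}+O(z^{-3}),\qquad\eta_1\sim\frac az,\qquad\eta_2\sim\frac{1-a}z .$$
The elementary symmetric functions of the $\eta_i$ are polynomials in $z$. The first is therefore $3z^2-t$, so $\eta_1+\eta_2=y_0$. The second is $\eta_0y_0+\eta_1\eta_2=3z+c$. The third is $3a(1-a)$. ∎

## References

[B] M. Bertola, *Boutroux curves with external field: equilibrium measures without a minimization problem*, arXiv:0705.3062.

[DHK] A. Deaño, D. Huybrechs, A. B. J. Kuijlaars, *Asymptotic zero distribution of complex orthogonal polynomials associated with Gaussian quadrature*, J. Approx. Theory 162 (2010), 2202–2224.

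[ES] A. Eremenko, M. Sodin, *The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory*, St. Petersburg Math. J. 3 (1992), 109–136.

[GR] A. A. Gonchar, E. A. Rakhmanov, *Equilibrium distributions and the rate of rational approximation of analytic functions*, Mat. Sb. 134(176) (1987), 306–352.

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992), 165–246.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, arXiv:1311.7101.

[KS] A. B. J. Kuijlaars, G. L. F. Silva, *S-curves in polynomial external fields*, arXiv:1311.7026.

[LV] A. Loureiro, W. Van Assche, *Ratio and limiting zero distribution asymptotics for symmetric multiple orthogonal polynomials*, arXiv:2609.02801.

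[MOS] A. Martínez-Finkelshtein, R. Orive, J. Sánchez-Lara, *Electrostatic partners and zeros of orthogonal and multiple orthogonal polynomials*, arXiv:2203.01419.

[MRS] A. Martínez-Finkelshtein, E. A. Rakhmanov, S. P. Suetin, *Asymptotics of type I Hermite–Padé polynomials for semiclassical functions*, arXiv:1502.01202.

[MS1] A. Martínez-Finkelshtein, G. L. F. Silva, *Critical measures for vector energy: global structure of trajectories of quadratic differentials*, Adv. Math. 302 (2016), 1137–1232.

[MS2] A. Martínez-Finkelshtein, G. L. F. Silva, *Critical measures for vector energy: asymptotics of non-diagonal multiple orthogonal polynomials for a cubic weight*, arXiv:1805.01748.

[MS3] A. Martínez-Finkelshtein, G. L. F. Silva, *Spectral curves, variational problems and the hermitian matrix model with external source*, arXiv:1907.08108.

[N] J. Nuttall, *Asymptotics of diagonal Hermite–Padé polynomials*, J. Approx. Theory 42 (1984), 299–386.

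[PS] M. van der Put, M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[R] E. A. Rakhmanov, *Zero distribution for Angelesco Hermite–Padé polynomials*, arXiv:1712.07055.

[VFZ] W. Van Assche, G. Filipuk, L. Zhang, *Multiple orthogonal polynomials associated with an exponential cubic weight*, arXiv:1306.3835.

[W] W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.
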